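\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
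\newcommand{\gp}{\mathfrak p}
\newcommand{\gP}{\mathfrak P}
\newcommand{\ga}{\mathfrak a}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\FT}{\operatorname{FT}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Nm}{\mathrm N}

\begin{document}

\title[Superlogarithmic lower bounds for Ihara constants]{Gauss Sums and Superlogarithmic Lower Bounds\\ for Ihara Constants over Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\F_q$, and let
\[
A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g}
\]
be the Ihara constant. For primes $p$, Serre's class field towers give $A(p)\gg\log p$. We show that this is not the true order of magnitude: there is a constant $c>0$ such that
\[
A(p)\geq c\,\log p\,\log\log\log p
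\]
for infinitely many primes $p$.

The proof rests on a new criterion for the existence of infinite towers, which does not use the Golod--Shafarevich theorem. If $n\mid p-1$ and the Gauss sums of the nontrivial characters of $\F_p^\times$ of order dividing $n$ are congruent to one another modulo a prime not dividing $pn$, then $A(p)\geq n-2$. We find primes satisfying the criterion by means of the Hasse--Davenport relations and a recent zero-free half-plane for Hecke $L$-functions.
\end{abstract}

\maketitle

\section{Introduction and main statements}

Let $q$ be a power of a prime $p$. By a curve over $\F_q$ we mean a smooth, projective, geometrically irreducible curve. Write $N_q(g)$ for the largest number of rational points on such a curve of genus $g$. The behaviour of $N_q(g)$ for fixed $q$ and large $g$ is governed by the constant
\[
A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g}
\]
of Ihara \cite{Ihara}. Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that $A(q)\le\sqrt q-1$, and modular curves give equality for square $q$ \cite{Ihara,TVZ}. No other value of $A(q)$ is known.

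If $q$ is not a prime, then $A(q)$ is at least a fixed power of $q$. Indeed, Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS}, extending a result of Zink \cite{Zink}, proved that $A(p^{2m+1})\gg p^m$ for $m\geq1$. These constructions depend on a proper subfield of $\F_q$.

Much less is known over prime fields. Serre \cite{Serre83,SerreBook} combined class field theory with the Golod--Shafarevich theorem to prove
\begin{equation}\label{eq:serre}
A(q)\geq c\log_2 q,
\end{equation}
where $\log_2$ is the logarithm to base $2$ and one may take $c=1/96$ \cite[Theorem 5.2.9]{NX}. His method has been refined many times for small primes; see the survey \cite{Beelen}. Kuhnt \cite{Kuhnt} and Duursma and Mak \cite{DM} used wild ramification of bounded depth. Most recently, Ma, Xing and Xing \cite{MXX} graded the relations of the tower group by the Zassenhaus filtration and obtained $A(2)\geq0.317779\cdots$ and $A(3)\geq0.496074\cdots$. The recursive towers of Bassa and Ritzenthaler \cite{BR} give $A(p)\geq2/(p-2)$ for $p\geq5$. To our knowledge, the order of magnitude in \eqref{eq:serre} has not been improved for any infinite set of primes, and it has remained possible that $A(p)=O(\log p)$.

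In this paper we rule out that possibility. Let $\overline\Z$ be the ring of all algebraic integers. For a nontrivial additive character $\psi$ of $\F_p$ and a character $\chi$ of $\F_p^\times$, put
\[
G(\chi,\psi)=-\sum_{x\in\F_p^\times}\chi(x)\psi(x)\in\overline\Z .
\]
With this sign, $G(1,\psi)=1$.

\begin{theorem}[Tower criterion]\label{thm:criterion}
Let $p$ be a prime, let $n\geq3$ be a divisor of $p-1$, and let $\lambda$ be a maximal ideal of $\overline\Z$ not containing $pn$. Suppose that, for some nontrivial $\psi$, the $n-1$ Gauss sums
\[
G(\chi,\psi),\qquad \chi^n=1,\quad\chi\neq1,
\]
are congruent to one another modulo $\lambda$. Then $\F_p(z)$ has an infinite Galois extension which is unramified outside $z=\infty$, in which the place $z=0$ splits completely, and whose upper ramification groups at $\infty$ are trivial beyond the index $n/(n-2)$. Moreover,
\[
A(p)\geq n-2 .
\]
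\end{theorem}

We apply the criterion with $n$ odd and $\lambda\mid2$. The Hasse--Davenport relations show that the hypothesis then costs only about $\varphi(n)/2$ binary conditions on $p$, while the conclusion has size $n$. Since $n/\varphi(n)$ is unbounded, we obtain the following result, in which $\gamma$ is Euler's constant.

\begin{theorem}\label{thm:main}
Let $\delta=10^{-6}$ and fix $0<\theta<\delta$. As $x\to\infty$, at least $x^{1-\theta-o(1)}$ primes $p\in[x/2,x]$ satisfy
\[
A(p)\geq\bigl(\theta e^{\gamma}-o(1)\bigr)\,\log_2p\,\log\log\log p .
\]
In particular,
\[
\limsup_{p\to\infty,\ p\ \mathrm{prime}}\ \frac{A(p)}{\log p}=\infty .
\]
\end{theorem}

Theorem \ref{thm:criterion} uses only classical results. Theorem \ref{thm:main} needs one recent input, namely the zero-free half-plane $\operatorname{Re}s>1-\delta$ for Hecke $L$-functions of cyclotomic fields, from the preprint \cite{OAI}. We state it as Theorem \ref{thm:zerofree} and use it as a black box, only in Proposition \ref{prop:primes}. Any wider half-plane may be substituted for it. Thus the preprint \cite{Liu} allows $\delta=1/8$. The extended Riemann hypothesis, of which a proof has been announced in \cite{ERH}, allows $\delta=1/2$.

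A principal reason for studying $A(q)$ is the bound of Tsfasman, Vl\u{a}du\c{t} and Zink for linear codes. Let $R_p(\Delta)$ be the largest asymptotic rate of linear codes over $\F_p$ with relative distance $\Delta$, and let $R_p^{\mathrm{GV}}(\Delta)$ be the Gilbert--Varshamov rate. Both lie below the Singleton bound $1-\Delta$.

\begin{corollary}\label{cor:codes}
Fix $0<\Delta<1$. As $p\to\infty$ through the primes of Theorem \ref{thm:main},
\[
\frac{1-\Delta-R_p(\Delta)}{1-\Delta-R_p^{\mathrm{GV}}(\Delta)}\ll\frac1{\log\log\log p}.
\]
So over these prime fields, algebraic geometry codes are closer to the Singleton bound than the Gilbert--Varshamov rate is, by an unbounded factor.
\end{corollary}

Our towers are cut out by the monodromy modulo $\lambda$ of the exponential sums
\begin{equation}\label{eq:sums}
\sum_{x_1,\dots,x_m}\psi\bigl(x_1^n+\dots+x_m^n+z\,Q(x_1,\dots,x_m)\bigr),
\end{equation}
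where $Q$ is a quadratic form. Neither the bound on the ramification nor the condition for $z=0$ to split depends on $m$ or $Q$. The tower becomes infinite when we let the number of variables grow.

The idea of obtaining a tower from the \'etale cohomology of a family, with split places where Frobenius is a scalar, is not new. It underlies Ihara's work, and it was developed by Frey, Kani and V\"olklein \cite{FKV} and by Rybakov \cite{Rybakov}, who proposed it as an approach to prime fields; see also \cite{GR}. In those papers the family is fixed and the level grows, so Frobenius must be exactly a scalar. Here the level is fixed and the family varies, so a congruence suffices. The geometric tools are due to Deligne \cite{SGA7,WeilI,WeilII} and Laumon \cite{Laumon}. The count of independent Gauss sums goes back to Yamamoto \cite{Yamamoto} and Kubert \cite{Kubert}.

The plan of the paper is the following. Section \ref{sec:2} relates $A(p)$ to towers with one split place and recalls two results on \'etale sheaves. Section \ref{sec:3} determines the local behaviour of \eqref{eq:sums} at $z=0$ and $z=\infty$. Section \ref{sec:4} proves Theorem \ref{thm:criterion}. Section \ref{sec:5} turns its hypothesis into a condition in a small quotient of a ray class group. Section \ref{sec:6} proves Theorem \ref{thm:main} and Corollary \ref{cor:codes}, and compares the method with class field towers.

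\section{Bounded ramification and \'etale sheaves}\label{sec:2}

\subsection{Towers with one split place}
Put $k=\F_p(z)$.

\begin{definition}
Let $c>1$. A Galois extension $M/k$ is \emph{$c$-bounded} if it is unramified outside $z=\infty$, the place $z=0$ splits completely in it, and its upper ramification groups at $\infty$ of index $v>c$ are trivial.
\end{definition}

The upper numbering is compatible with quotients. Hence composita and Galois subextensions of $c$-bounded extensions are $c$-bounded.

\begin{lemma}\label{lem:hurwitz}
If $k$ has an infinite $c$-bounded extension, then $A(p)\geq2/(c-1)$.
\end{lemma}

\begin{proof}
Let $M/k$ be a finite Galois subextension, of degree $D$. It has $D$ rational places above $z=0$, so its full constant field is $\F_p$. Let $\Gamma$ be a decomposition group at $\infty$. By Hilbert's formula \cite[Chapter IV]{LocalFields}, the different exponent there is
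\[
\int_{-1}^\infty(|\Gamma_u|-1)\,du=|\Gamma_0|\int_{-1}^\infty\Bigl(1-\frac1{|\Gamma^v|}\Bigr)dv\le(c+1)|\Gamma_0| .
\]
So the different has degree at most $(c+1)D$, and the Hurwitz formula gives $2g(M)-2\le(c-1)D$. Now let $D\to\infty$. The Hasse--Weil bound forces $g(M)\to\infty$, and the lemma follows.
\end{proof}

\subsection{Fourier transform and vanishing cycles}
In Sections \ref{sec:2}--\ref{sec:4} we fix $p$, $n$, $\lambda$ and $\psi$, with $3\le n\mid p-1$ and $pn\notin\lambda$. In particular $p$ is odd and $p\nmid n(n-2)$. Let $\ell$ be the rational prime below $\lambda$. Let $\cO$ be the completion of $\Z[\zeta_{pn}]$ at the prime below $\lambda$, and let $\kappa$ be its finite residue field.

For a regular function $u$ on an $\F_p$-scheme, $\cL_{\psi(u)}$ denotes the Artin--Schreier sheaf of $\cO$-modules on which the geometric Frobenius at a rational point $x$ acts by $\psi(u(x))$. Similarly $\cL_\chi$ denotes the Kummer sheaf on $\Gm$. We write $[r]$ for the $r$-th power map of $\A^1$ or $\Gm$.

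In the rest of this subsection we work over $\Fpb$ with $\Ql$-coefficients. For a constructible complex $\cK$ on $\A^1$ and $a\in\Fpb$, define
\[
d_a(\cK)=\sum_i(-1)^i\bigl(\dim\cH^i(\cK)_a-\dim\cH^i(\cK)_{\bar\eta}-\Sw_a\cH^i(\cK)\bigr),
\]
where $\bar\eta$ is a geometric generic point and $\Sw_a$ is the Swan conductor at $a$. This number is additive in distinguished triangles, and it is zero when the cohomology sheaves of $\cK$ are constant.

The Fourier transform from the $w$-line to the $t$-line is
\[
\FT(\cK)=R\mathrm{pr}_{t,!}\bigl(\mathrm{pr}_w^*\cK\otimes\cL_{\psi(tw)}\bigr)[1].
\]
It is an equivalence, it is exact for the perverse $t$-structure, and it exchanges constant complexes with complexes supported at $0$ \cite[\S1]{Laumon}. We need the following case of the principle of stationary phase. Recall that a representation of an inertia group $I$ has all breaks $<1$ exactly when the upper ramification group $I^1$ acts trivially.

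\begin{theorem}[{\cite[\S\S2.3--2.4]{Laumon}, \cite[\S7.4]{Katz}}]\label{thm:phase}
Let $\cK$ be a perverse sheaf on $\A^1$ which is tamely ramified at $\infty$. As a representation of the wild inertia group at $t=\infty$,
\[
\cH^{-1}(\FT\cK)_{\bar\eta}\cong\bigoplus_{a\in\Fpb}\cL_{\psi(at)}\otimes W_a ,
\]
where $W_a$ has all breaks $<1$ and $\dim W_a=d_a(\cK)$.
\end{theorem}

The numbers $d_a$ are computed by Deligne's version of Milnor's formula.

\begin{theorem}[{\cite[Proposition 2.1 and Th\'eor\`eme 2.4]{SGA7}}]\label{thm:milnor}
Let $X$ be smooth of dimension $m$ over $\Fpb$, and let $\phi:X\to\A^1$ be proper and flat, with finitely many critical points. Then $d_a(R\phi_*\Ql[m])$ is the sum of the Milnor numbers of the critical points in $\phi^{-1}(a)$. In particular, it is positive if and only if $a$ is a critical value of $\phi$.
\end{theorem}

\section{Local behaviour of the exponential sums}\label{sec:3}

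Let $m\geq1$, let $Q\in\F_p[x_1,\dots,x_m]$ be any quadratic form, and put $f=x_1^n+\dots+x_m^n$. Let $S$ be the affine $z$-line over $\F_p$ and let $\pi:\A^m\times S\to S$ be the projection. Define
\[
\cF_Q=R^m\pi_!\,\cL_{\psi(f+zQ)} .
\]

\subsection{The finite places}
The first assertion below is due to Deligne \cite[\S8]{WeilI}, \cite[(3.7.3)]{WeilII}. We repeat his argument because we need it with integral coefficients.

\begin{proposition}\label{prop:lisse}
The sheaf $\cF_Q$ is a lisse sheaf of free $\cO$-modules of rank $(n-1)^m$ on $S$, and $R^i\pi_!\cL_{\psi(f+zQ)}=0$ for $i\ne m$. The stalk of $\cF_Q$ at $z=0$ has an $\cO$-basis in which the geometric Frobenius is diagonal, with entries
\[
G(\chi_1,\psi)\cdots G(\chi_m,\psi),\qquad\chi_i^n=1,\quad\chi_i\ne1 .
\]
\end{proposition}

\begin{proof}
Let $\cL$ be the extension by zero of $\cL_{\psi(f+zQ)}$ to $\PP^m\times S$. We claim that $\cL$, reduced modulo any power of the maximal ideal of $\cO$, is locally acyclic over $S$. This is clear on $\A^m\times S$, where $\cL$ is lisse. Near a point of the hyperplane $x_0=0$, in a standard affine chart of $\PP^m$, our function is $\Phi/x_0^n$ with
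\[
\Phi=f(x)+z\,x_0^{\,n-2}Q(x).
\]
If $\Phi\ne0$ at the point, then \'etale locally $u=x_0\Phi^{-1/n}$ is part of a system of coordinates relative to $S$, and the function is $u^{-n}$. If $\Phi=0$ at the point, then $(x_0,\Phi)$ is part of such a system, because $\Phi$ restricts to $f$ on $x_0=0$ and the Fermat hypersurface is smooth. In both cases $\cL$ is \'etale locally the pullback of a sheaf on $\A^m$ under the projection $\A^m\times S\to\A^m$. The claim follows from \cite[Th.\ finitude, 2.16]{SGA4h}.

Since $\PP^m\times S\to S$ is proper, all the sheaves $R^i\pi_!\cL_{\psi(f+zQ)}$ are therefore lisse. It remains to compute their stalks at $z=0$.

As $n$ is a unit in $\cO$ and $n\mid p-1$, on $\A^1$ we have
\[
[n]_*\cO=\cO\oplus\bigoplus_{\chi^n=1,\ \chi\ne1}j_!\cL_\chi ,
\]
where $j:\Gm\to\A^1$ is the inclusion. Since $\cL_{\psi(x)}$ has no compactly supported cohomology on $\A^1$, this gives
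\[
R\Gamma_c(\A^1_{\Fpb},\cL_{\psi(x^n)})=\bigoplus_{\chi^n=1,\ \chi\ne1}R\Gamma_c(\Gm{}_{,\Fpb},\cL_\chi\otimes\cL_{\psi(x)}).
\]
The reduction of $\cL_\chi\otimes\cL_{\psi(x)}$ modulo $\lambda$ is tame at $0$ and has Swan conductor $1$ at $\infty$. So its $H^0_c$ and $H^2_c$ vanish and its $H^1_c$ has dimension one. Hence each summand on the right is a free $\cO$-module of rank one placed in degree $1$. By the trace formula, Frobenius acts on it by $G(\chi,\psi)$. The K\"unneth formula completes the proof.
\end{proof}

\subsection{The place at infinity}
Put
\[
c=\frac n{n-2},\qquad z=s^{n-2},\qquad t=s^n .
\]
Let $I_z$, $I_s$, $I_t$ be the inertia groups at $\infty$ of the three lines. Both coverings are tame, so the three wild inertia groups are identified. Under this identification,
\begin{equation}\label{eq:numbering}
I_z^{\,cv}=I_s^{\,nv}=I_t^{\,v}\qquad(v>0).
\end{equation}
For $a\in\Fpb$, let $\vartheta_a$ be the character of $I_z^{\,c}=I_t^{\,1}$ given by $\cL_{\psi(at)}$. These characters are pairwise distinct, because $\cL_{\psi((a-b)t)}$ has break exactly $1$ when $a\ne b$. They do not depend on $Q$.

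\begin{proposition}\label{prop:infinity}
The group $I_z^{\,v}$ acts trivially on $\cF_Q$ for every $v>c$. If $a\in\Fpb$ is a critical value of the polynomial $h=f+Q$, then $\vartheta_a$ occurs in the representation of $I_z^{\,c}$ on $\cF_Q\otimes\Ql$.
\end{proposition}

\begin{proof}
We work over $\Fpb$ with $\Ql$-coefficients.

\medskip
\noindent\textbf{Step 1. Rescaling.}
For $s\ne0$, the substitution $x=sy$ gives
\[
f(x)+s^{n-2}Q(x)=s^nh(y).
\]
Let $\pi':\A^m\times\Gm\to\Gm$ be the projection to the punctured $t$-line, and put $\cE=R^m\pi'_!\cL_{\psi(th(y))}$. By base change and Proposition \ref{prop:lisse}, the other sheaves $R^i\pi'_!\cL_{\psi(th(y))}$ vanish, and
\begin{equation}\label{eq:rescale}
[n-2]^*(\cF_Q\otimes\Ql)\cong[n]^*\cE\qquad\text{on }\Gm .
\end{equation}

\medskip
\noindent\textbf{Step 2. Compactifying the fibres of $h$.}
Let $X\subset\PP^m\times\A^1$ be the hypersurface
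\[
f(x)+x_0^{\,n-2}Q(x)=w\,x_0^n ,
\]
and let $\phi:X\to\A^1$ be the projection to the $w$-line. It is proper and flat. The open part $x_0\ne0$ of $X$ is $\A^m$, and $\phi=h$ there. The complement is $Z\times\A^1$, where $Z\subset\PP^{m-1}$ is the Fermat hypersurface. Since $Z$ is smooth, $\phi$ is smooth along this complement. Thus $X$ is smooth, and the critical points of $\phi$ are those of $h$. They are finite in number, because the leading forms $nx_i^{n-1}$ of the partial derivatives of $h$ have no common zero in $\PP^{m-1}$.

Put $\cK=R\phi_*\Ql[m]$. We check that $\cK$ is tame at $w=\infty$. After the base change $w=u^{-n}$ and the substitution $x_0=ux_0'$, the family becomes
\[
f(x)+u^{n-2}(x_0')^{n-2}Q(x)=(x_0')^n .
\]
This is smooth and proper near $u=0$. So the cohomology sheaves of $\cK$ become unramified at $\infty$ after a covering of degree $n$, as required.

\medskip
\noindent\textbf{Step 3. Stationary phase.}
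The cone of $Rh_!\Ql[m]\to\cK$ is the constant complex $R\Gamma(Z,\Ql)[m]$. Hence, by the projection formula,
\[
\FT(\cK)|_{\Gm}\cong\FT(Rh_!\Ql[m])|_{\Gm}\cong R\pi'_!\cL_{\psi(th(y))}[m+1]\cong\cE[1].
\]
Let $\cK_i$ be the perverse cohomology sheaves of $\cK$. By exactness of $\FT$, we have $\FT(\cK_0)|_{\Gm}\cong\cE[1]$. For $i\ne0$, the sheaf $\FT(\cK_i)$ is supported at $0$, so $\cK_i$ is constant. It follows that $d_a(\cK_0)=d_a(\cK)$ for all $a$.

By Step 2, Theorem \ref{thm:phase} applies to $\cK_0$. It shows that $I_t^{\,v}$ acts trivially on $\cE$ for $v>1$, and that $\vartheta_a$ occurs in the action of $I_t^{\,1}$ with multiplicity $d_a(\cK)$. By Theorem \ref{thm:milnor}, this multiplicity is positive when $a$ is a critical value of $h$. The proposition now follows from \eqref{eq:numbering} and \eqref{eq:rescale}.
\end{proof}

\section{Critical values and the tower criterion}\label{sec:4}

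To show that the sheaves $\cF_Q$ together cut out an infinite extension, we prove that every nonzero element of $\Fpb$ is a critical value of some $f+Q$ with $Q$ defined over $\F_p$. This statement plays the role that the Golod--Shafarevich theorem plays for class field towers.

\subsection{Prescribing a critical value}

\begin{lemma}\label{lem:powersums}
Let $E=\F_{p^d}$ and $\alpha\in E^\times$. There are an integer $m\geq1$ and elements $\xi_1,\dots,\xi_m\in E$, not necessarily distinct, such that
\[
\sum_{j=1}^m\xi_j^{\,n}=\alpha\qquad\text{and}\qquad\sum_{j=1}^m\xi_j^{\,1+(n-1)p^r}=0\quad(1\le r\le d-1).
\]
\end{lemma}

\begin{proof}
Put $n_r=1+(n-1)p^r$ for $0\le r<d$, so that $n_0=n$. The finite sums of the vectors $(\xi^{n_r})_r$ with $\xi\in E$ form an $\F_p$-subspace of $E^d$. We must show that it contains $(\alpha,0,\dots,0)$. Every $\F_p$-linear form on $E^d$ is $(y_r)\mapsto\sum_r\Tr_{E/\F_p}(b_ry_r)$ for some $b_r\in E$. So it suffices to prove that
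\begin{equation}\label{eq:trace}
\sum_{r=0}^{d-1}\sum_{i=0}^{d-1}b_r^{\,p^i}\xi^{\,n_rp^i}=0\qquad\text{for all }\xi\in E
\end{equation}
implies $b_0=0$.

Reduce the exponents in \eqref{eq:trace} modulo $p^d-1$ to the range $[1,p^d-1]$. The left side becomes a polynomial of degree less than $p^d$ which vanishes on $E$, so all its coefficients are zero. Multiplication by $p$ modulo $p^d-1$ rotates the $d$ digits of an exponent in base $p$. Since $n<p$, the number $n_0$ has exactly one nonzero digit, while $n_r$ has exactly two for $r\geq1$. Hence $n_rp^i\equiv n$ only for $r=i=0$. The coefficient of $\xi^n$ is therefore $b_0$.
\end{proof}

\begin{proposition}\label{prop:critical}
For every $a\in\Fpb^\times$ there are $m\geq1$ and a quadratic form $Q\in\F_p[x_1,\dots,x_m]$ such that $a$ is a critical value of $x_1^n+\dots+x_m^n+Q$.
\end{proposition}

\begin{proof}
Since $p\nmid2(n-2)$, we may put $\alpha=a/(1-n/2)$. Choose $E=\F_{p^d}$ containing $\alpha$, and let $\xi=(\xi_1,\dots,\xi_m)$ be given by Lemma \ref{lem:powersums}. Define a symmetric matrix over $\F_p$ and a quadratic form by
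\[
B_{ij}=-n\Tr_{E/\F_p}\bigl(\alpha^{-1}\xi_i^{\,n-1}\xi_j^{\,n-1}\bigr),\qquad Q(x)=\frac12\sum_{i,j}B_{ij}x_ix_j .
\]
Then
\[
\frac{\partial Q}{\partial x_i}(\xi)=\sum_jB_{ij}\xi_j=-n\sum_{r=0}^{d-1}\bigl(\alpha^{-1}\xi_i^{\,n-1}\bigr)^{p^r}\sum_j\xi_j^{\,1+(n-1)p^r}=-n\,\xi_i^{\,n-1}.
\]
So $\xi$ is a critical point of $f+Q$. The same identity gives $Q(\xi)=-\frac n2\sum_i\xi_i^n=-\frac n2\alpha$. Hence $f(\xi)+Q(\xi)=(1-n/2)\alpha=a$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:criterion}}
Let $\beta\in\cO$ be one of the $n-1$ Gauss sums in the statement. It divides $p$, so it is a unit. For a quadratic form $Q$ in $m$ variables, twist $\cF_Q$ by the character of $\Gal(\Fpb/\F_p)$ which sends the geometric Frobenius to $\beta^{-m}$. This does not change the action of any inertia group. We obtain a representation and its reduction,
\[
\rho_Q:\pi_1(S)\to\GL_{(n-1)^m}(\cO),\qquad\bar\rho_Q:\pi_1(S)\to\GL_{(n-1)^m}(\kappa).
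\]
Let $M_Q/k$ be the finite Galois extension cut out by $\bar\rho_Q$. It is unramified outside $\infty$. By Proposition \ref{prop:lisse} and the hypothesis on the Gauss sums, $\bar\rho_Q$ sends the Frobenius at $z=0$ to the identity, so this place splits completely. With Proposition \ref{prop:infinity}, this shows that $M_Q$ is $c$-bounded for $c=n/(n-2)$.

Let $M$ be the compositum of the fields $M_Q$ for all $m$ and all $Q$. It is $c$-bounded, and we claim that it is infinite. Let $\sigma\in I_z^{\,c}$ act trivially on $M$. Then each $\rho_Q(\sigma)$ lies in the kernel of reduction, which is a pro-$\ell$ group. Since $I_z^{\,c}$ is a pro-$p$ group, $\rho_Q(\sigma)=1$ for every $Q$. Propositions \ref{prop:infinity} and \ref{prop:critical} now give $\vartheta_a(\sigma)=1$ for every $a\in\Fpb^\times$. Thus infinitely many distinct characters of $I_z^{\,c}$ factor through its image in $\Gal(M/k)$, which proves the claim.

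Finally, Lemma \ref{lem:hurwitz} gives
\[
A(p)\geq\frac2{c-1}=n-2 .
\]
This completes the proof. \qed

\section{Gauss sums modulo $2$ and ray class groups}\label{sec:5}

From now on $n\geq3$ is odd, $K=\Q(\zeta_n)$, and $\lambda$ is a fixed maximal ideal of $\overline\Z$ above $2$. The prime $p$ will vary.

\subsection{The Jacobi sum character}
For a prime $\gp\nmid2n$ of $K$, let $\chi_\gp$ be the $n$-th power residue character of $\cO_K/\gp$. Choose a nontrivial additive character $\psi_\gp$ of this field. For $a,b\in\Z/n\Z$, put
\[
G_\gp(a)=-\sum_{x\ne0}\chi_\gp(x)^a\psi_\gp(x),\qquad J_{a,b}(\gp)=\frac{G_\gp(a)G_\gp(b)}{G_\gp(a+b)} .
\]
The number $J_{a,b}(\gp)$ lies in $\cO_K$, divides $\Nm\gp$, and does not depend on $\psi_\gp$. Extend $J_{a,b}$ multiplicatively to the fractional ideals prime to $2n$.

Weil \cite{Weil} proved that $J_{a,b}$ is a Hecke character with modulus $n^2$. That is, there are integers $k_\sigma$, depending on $a$ and $b$, such that
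\[
J_{a,b}\bigl((\alpha)\bigr)=\prod_{\sigma\in\Gal(K/\Q)}\sigma(\alpha)^{k_\sigma}\qquad\text{whenever }\alpha\equiv1\ (\mathrm{mod}^\times\ n^2).
\]
(If one of $a$, $b$, $a+b$ is zero, then $J_{a,b}$ is $1$ or the norm, and this is obvious.) Consequently
\[
\Theta:\ \ga\longmapsto\bigl(J_{a,b}(\ga)\bmod\lambda\bigr)_{a,b}\in(\overline\F_2^{\,\times})^{n^2}
\]
is a homomorphism on the ray class group of $K$ modulo $2n^2$. Let $h_n$ be the order of its image.

\begin{lemma}\label{lem:theta}
Let $\gp\nmid2n$ be a prime of $K$ of degree one, with norm $p$. If $\Theta(\gp)=1$, then $A(p)\geq n-2$.
\end{lemma}

\begin{proof}
We have $n\mid p-1$. The hypothesis says that $a\mapsto G_\gp(a)\bmod\lambda$ is a homomorphism $\Z/n\Z\to\overline\F_2^{\,\times}$. The $n$-th roots of unity stay distinct modulo $\lambda$, and $\chi_\gp$ takes all of them as values. So there is $y\in\F_p^\times$ with $G_\gp(a)\equiv\chi_\gp(y)^a$ for all $a$. For $\psi(x)=\psi_\gp(yx)$ we get
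\[
G(\chi_\gp^a,\psi)=\chi_\gp(y)^{-a}G_\gp(a)\equiv1\pmod\lambda ,
\]
and Theorem \ref{thm:criterion} applies.
\end{proof}

\subsection{Distribution relations}
Let $\gp\nmid2n$ have degree one and norm $p$. For $a\in\Z/n\Z$ and $r\mid n$, the following congruences hold modulo $\lambda$:
\begin{align}
G_\gp(a)G_\gp(-a)&\equiv1,\label{eq:odd}\\
G_\gp(a)^2&\equiv\chi_\gp(2)^{-2a}\,G_\gp(2a),\label{eq:square}\\
\prod_{j=0}^{r-1}G_\gp(a+jn/r)&\equiv\chi_\gp(r)^{-ra}\,G_\gp(ra).\label{eq:HD}
\end{align}
Indeed, the left side of \eqref{eq:odd} is $1$ or $p$. Congruence \eqref{eq:square} holds because squaring is additive modulo $2$. By the Hasse--Davenport product formula \cite[Theorem 11.3.5]{BEW}, the two sides of \eqref{eq:HD} differ by the factor $\prod_jG_\gp(jn/r)=p^{(r-1)/2}$, which is odd.

\begin{example}\label{ex:small}
Let $n=5$ or $7$, let $p\equiv1\pmod n$, and suppose that $2$ is an $n$-th power modulo $p$. Put $u=G_\gp(1)\bmod\lambda$. By \eqref{eq:odd} and \eqref{eq:square}, we have $G_\gp(\pm2^i)\equiv u^{\pm2^i}$. Since $4\equiv-1\pmod5$ and $8\equiv1\pmod7$, this gives $u^n=1$. Every nonzero class modulo $n$ has the form $\pm2^i$, so $\Theta(\gp)=1$ and $A(p)\geq n-2$. For instance, $151\mid2^{15}-1$ and $631\mid2^{45}-1$, whence
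\[
A(151)\geq3\qquad\text{and}\qquad A(631)\geq5 .
\]
\end{example}

For general $n$, let $U$ be the universal ordinary distribution of level $n$. This is the abelian group with generators $\langle a\rangle$ for $a\in\Z/n\Z$ and relations
\[
\langle ra\rangle=\sum_{j=0}^{r-1}\langle a+jn/r\rangle\qquad(r\mid n).
\]
The group $(\Z/n\Z)^\times$ acts on it by $\sigma_b\langle a\rangle=\langle ab\rangle$.

\begin{theorem}[{\cite{Kubert}; see also \cite[Chapter 2]{Lang}}]\label{thm:kubert}
The group $U$ is free of rank $\varphi(n)$, and $U\otimes\Q$ is the regular representation of $(\Z/n\Z)^\times$.
\end{theorem}

\begin{proposition}\label{prop:size}
Let $\omega(n)$ be the number of prime divisors of $n$. Then
\[
h_n\le2\,n^{\omega(n)+1}\,2^{\varphi(n)/2}.
\]
\end{proposition}

\begin{proof}
Every ray class contains a prime $\gp\nmid2n$ of degree one, and $\Theta(\gp)$ is determined by the function $a\mapsto G_\gp(a)\bmod\lambda$. So it suffices to count these functions. Sort the primes of degree one by the values of $\chi_\gp$ at the prime divisors of $2n$. This gives at most $n^{\omega(n)+1}$ classes.

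Let $\gp$ and $\gp'$ lie in the same class, and put $D(a)=G_\gp(a)/G_{\gp'}(a)\bmod\lambda$. By \eqref{eq:HD}, the map $\langle a\rangle\mapsto D(a)$ defines a homomorphism $U\to\overline\F_2^{\,\times}$. By \eqref{eq:odd} and \eqref{eq:square}, it kills $(1+\sigma_{-1})U$ and $(2-\sigma_2)U$. Squaring is bijective on $\overline\F_2^{\,\times}$, so the homomorphism factors through
\[
V=U^-/(2-\sigma_2)U^-,
\]
where $U^-$ is the $(-1)$-eigenspace of $\sigma_{-1}$ on $U\otimes\Z[1/2]$. Fixing $\gp'$, we see that each class contributes at most $|V|$ functions.

By Theorem \ref{thm:kubert}, the module $U^-$ is free over $\Z[1/2]$, and
\[
|V|\le\det(2-\sigma_2\mid U^-)=\prod_\nu\bigl(2-\nu(2)\bigr),
\]
where $\nu$ runs over the $\varphi(n)/2$ odd characters of $(\Z/n\Z)^\times$. Let $d\geq1$ be minimal with $2^d\equiv\varepsilon\pmod n$ for some $\varepsilon=\pm1$. Then $\nu(2)$ takes each $d$-th root of $\varepsilon$ equally often. Also $2^d\geq n-1\geq\varphi(n)$. Therefore
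\[
|V|\le(2^d-\varepsilon)^{\varphi(n)/2d}\le2^{\varphi(n)/2}\exp\Bigl(\frac{\varphi(n)}{2d\cdot2^d}\Bigr)\le2\cdot2^{\varphi(n)/2}. \qedhere
\]
\end{proof}

\section{New lower bounds for Ihara constants over large prime fields}\label{sec:6}

\subsection{Primes satisfying the criterion}
We need primes in the kernel of $\Theta$ whose norm is bounded by a fixed power of $h_n$. This is far below the discriminant of $K$, so theorems of Linnik type do not suffice. We use the following result instead.

\begin{theorem}[{\cite[Theorem 1.2]{OAI}}]\label{thm:zerofree}
Let $\delta=10^{-6}$. If $F$ is a cyclotomic field containing the twelfth roots of unity and $\eta$ is a Hecke character of $F$ of finite order, then $L(s,\eta)$ has no zero with $\operatorname{Re}s>1-\delta$.
\end{theorem}

The arguments below are valid for any $\delta\in(0,1/2]$ for which this statement holds.

\begin{proposition}\label{prop:primes}
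There is an absolute constant $C$ with the following property. If $n\geq3$ is odd, $x>12n$, and
\[
x^\delta\geq C\,h_nn^2\log x ,
\]
then at least $x/(C\,h_nn\log x)$ primes $p\in[x/2,x]$ satisfy $A(p)\geq n-2$.
\end{proposition}

\begin{proof}
Let $F=\Q(\zeta_{12n})$. Its degree is at most $4n$, and its discriminant $D_F$ satisfies $\log|D_F|\ll n\log n$. The map $\Theta'=\Theta\circ\Nm_{F/K}$ is a homomorphism on the ray class group of $F$ modulo $2n^2$. Its image $H$ has order at most $h_n$. Each character of $H$ gives a primitive Hecke character $\eta$ of $F$ of finite order, whose conductor $\mathfrak f$ divides $2n^2$. Thus $\log(|D_F|\,\Nm\mathfrak f)\ll n\log n$.

Fix a nonzero smooth function $W$ supported in $[1/2,1]$ with $0\le W\le1$, and let $\widetilde W$ be its Mellin transform. Let $\Lambda$ be the von Mangoldt function of $F$. The explicit formula \cite[\S5.5]{IK} reads
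\[
\sum_\ga\eta(\ga)\Lambda(\ga)W(\Nm\ga/x)=\mathbf 1_{\{\eta=1\}}\widetilde W(1)x-\sum_\rho\widetilde W(\rho)x^\rho ,
\]
where $\rho$ runs over all zeros of $L(s,\eta)$. The trivial zeros contribute $O(n)$. There are $O(n\log(n(|T|+2)))$ nontrivial zeros with $|\operatorname{Im}\rho-T|\le1$, by \cite[Proposition 5.7]{IK}, and $\widetilde W$ decays rapidly in vertical strips. By Theorem \ref{thm:zerofree}, the sum over $\rho$ is therefore $O(x^{1-\delta}n\log n)$. All implied constants are absolute.

On the left side, the ideals whose norm is not a prime contribute $O(n\sqrt x\log x)$. The remaining ideals are primes of degree one, and they do not divide $6n$ because $x>12n$. Averaging over the characters of $H$, we obtain
\[
\sum_{\substack{\gP\text{ of degree one}\\ \Theta'(\gP)=1}}W(\Nm\gP/x)\log\Nm\gP=\frac{\widetilde W(1)\,x}{|H|}+O\bigl(x^{1-\delta}n^2\log x\bigr).
\]
If $C$ is large, the right side is at least $\widetilde W(1)x/(2h_n)$. Each rational prime $p$ contributes at most $4n\log x$ to the left side. If it contributes at all, then $p\in[x/2,x]$, and Lemma \ref{lem:theta} applies to $\gp=\Nm_{F/K}\gP$.
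\end{proof}

\subsection{The proofs of Theorem \ref{thm:main} and Corollary \ref{cor:codes}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Y=2\theta\log_2x$, and let $P$ be the product of the odd primes up to $\frac12\log Y$. Then $P=Y^{1/2+o(1)}$, and Mertens' theorem gives
\[
\frac P{\varphi(P)}\sim\frac{e^\gamma}2\log\log Y\sim\frac{e^\gamma}2\log\log\log x .
\]
Let $b$ be the largest odd integer not exceeding $Y/\varphi(P)$, and take $n=bP$. Then $n$ is odd, $\varphi(n)\le b\,\varphi(P)\le Y$, and
\[
n\sim\frac{YP}{\varphi(P)}\sim\theta e^\gamma\log_2x\,\log\log\log x .
\]
Since $n^{\omega(n)+1}\le\exp(O((\log n)^2))=x^{o(1)}$, Proposition \ref{prop:size} gives
\[
h_n\le2^{Y/2}x^{o(1)}=x^{\theta+o(1)} .
\]
As $\theta<\delta$, Proposition \ref{prop:primes} applies for all large $x$. It yields at least $x^{1-\theta-o(1)}$ primes $p\in[x/2,x]$ with $A(p)\geq n-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:codes}]
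Algebraic geometry codes give $R_p(\Delta)\geq1-\Delta-1/A(p)$ \cite{TVZ}. On the other hand, if $H_2$ is the binary entropy function, then
\[
1-\Delta-R_p^{\mathrm{GV}}(\Delta)=\frac{H_2(\Delta)}{\log_2p}-\Delta\log_p\frac p{p-1}\sim\frac{H_2(\Delta)}{\log_2p}.
\]
The corollary now follows from Theorem \ref{thm:main}.
\end{proof}

\subsection{Comparison with class field towers}
Serre's construction starts from a cover of the projective line with $d$ branch points. The Golod--Shafarevich inequality allows about $d^2/4$ rational places to split, which gives a limit of order $d$. Each of these places has to satisfy $d$ quadratic residue conditions, and such places are guaranteed only while $2^d$ is at most a power of $p$. So the limit has the same order as the number of binary conditions imposed on one place, and this is the source of the logarithm in \eqref{eq:serre}.

In Theorem \ref{thm:criterion} only one place splits. The limit is large because the ramification at $\infty$ barely exceeds that of the genus zero cover $y^p-y=z$. The Frobenius element at the split place is made of Gauss sums, and the relations among them reduce the number of conditions to about $\varphi(n)/2$ for a limit $n-2$.

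The bound $n-2$ cannot be improved by an argument that is valid over all finite fields. For a square $q$ and $n=\sqrt q+1$, the Gauss sums over $\F_q$ of order dividing $n$ are all equal for a suitable $\psi$ (omitting the trivial character), and $n-2=\sqrt q-1$ is exactly the Drinfeld--Vl\u{a}du\c{t} bound.

Theorem \ref{thm:main} concerns a sparse set of primes, and the criterion says nothing about $p=2$ or $3$. Since $n/\varphi(n)\ll\log\log n$, the argument of this section cannot gain more than the factor $\log\log\log p$. We do not know whether $A(p)/\log p\to\infty$ along all primes, or whether $A(p)\geq p^{\varepsilon}$ for some $\varepsilon>0$ and infinitely many primes $p$.

\begin{thebibliography}{99}

\bibitem{BBGS} A. Bassa, P. Beelen, A. Garcia and H. Stichtenoth, \emph{Towers of function fields over non-prime finite fields}, Mosc. Math. J. \textbf{15} (2015), 1--29.

\bibitem{BR} A. Bassa and C. Ritzenthaler, \emph{Good recursive towers over prime fields exist}, Math. Ann. \textbf{378} (2020), 599--604.

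\bibitem{Beelen} P. Beelen, \emph{A survey on recursive towers and Ihara's constant}, arXiv:2203.03310.

\bibitem{BEW} B. C. Berndt, R. J. Evans and K. S. Williams, \emph{Gauss and Jacobi sums}, Wiley, 1998.

\bibitem{SGA7} P. Deligne, \emph{La formule de Milnor}, SGA 7 II, Expos\'e XVI, Lecture Notes in Math. 340, Springer, 1973, 197--211.

\bibitem{WeilI} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem{SGA4h} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{WeilII} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{DV} V. G. Drinfeld and S. G. Vl\u{a}du\c{t}, \emph{Number of points of an algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem{DM} I. Duursma and K.-H. Mak, \emph{On lower bounds for the Ihara constants $A(2)$ and $A(3)$}, Compos. Math. \textbf{149} (2013), 1108--1128.

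\bibitem{FKV} G. Frey, E. Kani and H. V\"olklein, \emph{Curves with infinite $K$-rational geometric fundamental group}, in: Aspects of Galois theory, London Math. Soc. Lecture Note Ser. 256, Cambridge Univ. Press, 1999, 85--118.

\bibitem{GR} S. Galkin and S. Rybakov, \emph{A family of K3 surfaces and towers of algebraic curves over finite fields}, arXiv:1910.14379.

\bibitem{Ihara} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 721--724.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Katz} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem{Kubert} D. S. Kubert, \emph{The universal ordinary distribution}, Bull. Soc. Math. France \textbf{107} (1979), 179--202.

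\bibitem{Kuhnt} T. Kuhnt, \emph{Generalizations of Golod--Shafarevich and applications}, Ph.D. thesis, University of Illinois at Urbana-Champaign, 2002.

\bibitem{Lang} S. Lang, \emph{Cyclotomic fields I and II}, Graduate Texts in Math. 121, Springer, 1990.

\bibitem{Laumon} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987), 131--210.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{MXX} L. Ma, C. Xing and Z. Xing, \emph{Zassenhaus filtrations and Golod--Shafarevich methods for Ihara constants}, arXiv preprint, October 2026.

\bibitem{NX} H. Niederreiter and C. Xing, \emph{Rational points on curves over finite fields: theory and applications}, London Math. Soc. Lecture Note Ser. 285, Cambridge Univ. Press, 2001.

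\bibitem{OAI} OpenAI, \emph{Primitive roots for every admissible integer base}, preprint, 4 October 2026, \url{https://github.com/openai/math}.

\bibitem{ERH} OpenAI, \emph{The extended Riemann hypothesis for Dedekind zeta functions}, preprint, December 2026.

\bibitem{Rybakov} S. Rybakov, \emph{Families of algebraic varieties and towers of algebraic curves over finite fields}, arXiv:1710.05395.

\bibitem{LocalFields} J.-P. Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\bibitem{Serre83} J.-P. Serre, \emph{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{296} (1983), 397--402.

\bibitem{SerreBook} J.-P. Serre, \emph{Rational points on curves over finite fields}, Documents Math\'ematiques 18, Soc. Math. France, 2020.

\bibitem{TVZ} M. A. Tsfasman, S. G. Vl\u{a}du\c{t} and Th. Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. \textbf{109} (1982), 21--28.

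\bibitem{Weil} A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.

\bibitem{Yamamoto} K. Yamamoto, \emph{On a conjecture of Hasse concerning multiplicative relations of Gaussian sums}, J. Combinatorial Theory \textbf{1} (1966), 476--489.

\bibitem{Zink} Th. Zink, \emph{Degeneration of Shimura surfaces and a problem in coding theory}, in: Fundamentals of computation theory, Lecture Notes in Comput. Sci. 199, Springer, 1985, 503--511.

\end{thebibliography}

\end{document}
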